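\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem*{defi}{Definition}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathrm{RR}}
\newcommand{\hskn}{K3^{[n]}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\sq}{\sqrt{\td_X}}
\newcommand{\prf}{\noindent{\it Proof.~}}
\newcommand{\eprf}{\hfill $\square$ \smallskip\par}

\begin{document}
\title[Lagrangian planes and singular fibres]{Lagrangian planes and singular fibres on holomorphic symplectic manifolds of arbitrary deformation type}
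\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the square of a line in a Lagrangian $\IP^n$, valid on every irreducible holomorphic symplectic manifold of dimension $2n$. If the bound is attained, the class of the plane is given by Song's formula and the Riemann--Roch polynomial is that of $\hskn$-type. We deduce that a Lagrangian fibration which has a section and is semistable in codimension one has a discriminant of degree at most $6(n+3)$, whatever the deformation type and the polarization of the fibres.
\end{abstract}
\maketitle

\section{Introduction}

Two kinds of geometric data enter Camere's study \cite{Camere} of moduli spaces of lattice polarized irreducible holomorphic symplectic (IHS) manifolds. The first consists of the walls removed from the period domain, which account for flops. The second consists of the singular fibres of the Lagrangian fibrations which are mirror to the boundary curves. For $K3$ surfaces each is governed by one number: a smooth rational curve has square $-2$, and the Euler numbers of the fibres of an elliptic fibration add up to $24$. Here we look for the counterparts of these two numbers in dimension $2n$, with no assumption on the deformation type.

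The counterpart of a smooth rational curve is a Lagrangian plane $P\cong\IP^n\subset X$. Let $\ell$ be the class of a line in $P$, and let $q$ be the Beauville--Bogomolov--Fujiki form. Hassett and Tschinkel \cite{HT} predicted that $q(\ell)$ depends only on the deformation type, and that it equals $-(n+3)/2$ for $\hskn$-type. After work in low dimensions, including \cite{HHT,BJ}, this value was established by Bakker \cite{Bakker}. Nanni \cite{Nanni} obtained $-(n+1)/2$ for generalized Kummer type. These proofs use an explicit member of the deformation class or its cohomology ring.

We show in \S\ref{walls} that the number $n+3$ is universal. The form $q$ has a natural scale, a positive constant $r_X$ defined by $c_2(X)$, which is $(n+3)/4$ for $\hskn$-type. Theorem \ref{main} states that
\[
q(\ell)\ \geq\ -\frac{(n+3)^2}{8r_X}
\]
for every Lagrangian plane in every IHS manifold. If equality holds for a single plane, then the Riemann--Roch polynomial of $X$ is that of $\hskn$-type, up to the scale of $q$. Equality is also equivalent to a closed formula for the class of $P$. This formula was conjectured by Song \cite{Song} for $\hskn$-type, and proved there by Oberdieck \cite{Oberdieck} when $\ell$ is primitive. The inequality has a version for several disjoint planes, and the other known Riemann--Roch polynomial, that of generalized Kummer varieties, is also an equality case of it.

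The proof compares $[P]$ with the class which appears in Song's formula. We show in \S\ref{virtual} that this class behaves like a Lagrangian plane on any IHS manifold, and that it lies together with $[P]$ in a subspace on which the intersection form is definite. The main input is an identity for $\sq$ due to Jiang \cite{Jiang}. The idea of combining that identity with the Hodge--Riemann relations also comes from his paper.

In \S\ref{fibres} we consider a Lagrangian fibration $f:X\rightarrow\IP^n$ which has a section and is semistable in codimension one. Theorem \ref{discr} states that the singular fibres over a general line have at most $6(n+3)$ irreducible components in total, and that equality again forces the Riemann--Roch polynomial of $\hskn$-type. The closest earlier result is Sawon's formula \cite{Sawon} for the degree of the discriminant in terms of $\int_X\sq$, from which we borrow the computation of $c_2(X)$. When a line bundle on $X$ restricts to a principal polarization of the fibres, the Riemann--Roch polynomial was already known \cite{RiosOrtiz,DHMV}. We make no assumption on the polarization, and the components of the discriminant may be polarized differently. Finally, \S\ref{examples} shows that all our bounds are attained.

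The scope of these results is limited in two ways. We do not prove that $q(\ell)$ is constant on an arbitrary deformation class, and we do not treat walls whose exceptional loci have dimension greater than $n$. Moreover, although every IHS manifold with $b_2\geq5$ is now known to deform to a fibred one \cite{EM,OpenAI}, we do not know that the fibration can be chosen semistable and with a section.

\section{Preliminary notions}

\subsection{IHS manifolds and characteristic classes}

Throughout, $X$ is an IHS manifold of dimension $2n$, not necessarily projective, with symplectic form $\sigma$. General references are \cite{Fujiki,Huybrechts}. The form $q$ has signature $(3,b_2-3)$. We use it to identify $H_2(X,\IQ)$ with $H^2(X,\IQ)$, so that the degree of a class $y$ on a curve of class $\ell$ is $q(y,\ell)$.

By the Fujiki relations, there are constants $C_X>0$ and $r_X$ such that, for every $y\in H^2(X,\IC)$,
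\begin{equation}\label{fujiki}
\int_X y^{2n}=C_X\,q(y)^n,\qquad
\int_X c_2(X)\,y^{2n-2}=\frac{24\,r_X\,C_X}{2n-1}\,q(y)^{n-1}.
\end{equation}
We have $r_X>0$, since $X$ carries a Ricci-flat K\"ahler metric which is not flat. The product $r_X\,q(\ell)$, for a curve class $\ell$, does not change when $q$ is rescaled. One has $r_X=(n+3)/4$ for $\hskn$-type and $r_X=(n+1)/4$ for generalized Kummer type.

The {\it Riemann--Roch polynomial} $\RR_X$ is characterized by
\begin{equation}\label{rr}
\int_X e^y\td_X=\RR_X(q(y))\qquad\text{for all }y\in H^2(X,\IR).
\end{equation}
In particular $\RR_X(0)=\chi(\mathcal{O}_X)=n+1$. The odd Chern classes of $X$ vanish rationally, so $\sq$ has components only in degrees divisible by four.

\subsection{Lefschetz operators}

Let $h$ be the operator which acts on $H^d(X,\IC)$ as $d-2n$, and let $L_y$ be the cup product with $y\in H^2(X,\IC)$. We need the following part of the theory of Looijenga--Lunts and Verbitsky.

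\begin{teo}[\cite{LL,Verbitsky}]\label{llv}\
\begin{enumerate}
\item There are operators $F_y$ of degree $-2$ on $H^*(X,\IC)$, depending linearly on $y$, such that
\[
[L_y,F_y]=\tfrac12\,q(y)\,h.
\]
If $q(y)\neq0$, then $2F_y/q(y)$ is the dual Lefschetz operator of $y$.
\item The identity component of the spin group of $H^2(X,\IR)$ acts on $H^*(X,\IR)$ by graded algebra automorphisms. This action preserves $\int_X$ and is the standard one in degree two.
\end{enumerate}
\end{teo}

The next identity is a consequence of the wheeling theorem in Rozansky--Witten theory.

\begin{teo}[\cite{Jiang}; see also \cite{Beckmann,Markman}]\label{jiang}
For every $y\in H^2(X,\IC)$,
\[
(F_y-r_XL_y)\sq=0.
\]
\end{teo}

Jiang states it for the contraction with $\sigma^{-1}$, that is, for $y=\overline{\sigma}$. The general case follows by linearity, because the classes $\overline\sigma$ of the small deformations of $X$ span $H^2(X,\IC)$. In the language of \cite{Beckmann,Markman}, it says that $\mathcal{O}_X$ is atomic, with extended Mukai vector $\alpha+r_X\beta$.

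\subsection{Lagrangian submanifolds}

On $H^{2n}(X,\IR)$ we use the symmetric form
\[
\langle a,b\rangle:=(-1)^n\int_X ab.
\]
If $Z\subset X$ is a Lagrangian submanifold, its normal bundle is $\Omega_Z$. Hence
\begin{equation}\label{lagr}
\langle [Z],[Z]\rangle=\chi_{\mathrm{top}}(Z),\qquad \sq\,|_Z=\td_Z\,e^{-c_1(Z)/2}.
\end{equation}
A {\it Lagrangian plane} is a submanifold $P\subset X$ isomorphic to $\IP^n$. We will use the polynomial
\[
B(t):=\chi\Bigl(\IP^n,\mathcal{O}\bigl(t-\tfrac{n+1}{2}\bigr)\Bigr)=\binom{t+\frac{n-1}{2}}{n}.
\]
It satisfies $B(-t)=(-1)^nB(t)$. We have $|B(t)|\leq1$ for $|t|\leq\frac{n+1}{2}$, the function $B$ is strictly increasing for $t\geq\frac{n+1}{2}$, and
\begin{equation}\label{values}
B\bigl(\tfrac{n+1}{2}\bigr)=1,\qquad B\bigl(\tfrac{n+3}{2}\bigr)=n+1.
\end{equation}

\section{Virtual planes}\label{virtual}

In this section we attach a class of middle degree to every point of the quadric
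\[
\mathcal{Q}:=\lbrace x\in H^2(X,\IR)\mid q(x)=-2r_X\rbrace.
\]
The points of $\mathcal{Q}$ need not be rational or of type $(1,1)$.

\begin{defi}
The {\it virtual plane} $z(x)\in H^{2n}(X,\IR)$ associated to $x\in\mathcal{Q}$ is the component of degree $2n$ of $e^x\sq$. We also set
\[
W_x:=\lbrace a\in H^{2n}(X,\IR)\mid ya=0\ \text{ for all } y\in H^2(X,\IR)\text{ with }q(x,y)=0\rbrace.
\]
\end{defi}

\begin{pro}\label{vanishing}
Let $x\in\mathcal{Q}$. The class $e^x\sq$ has no component of degree greater than $2n$, and $z(x)\in W_x$.
\end{pro}
\prf
Put $v:=e^x\sq$. By Theorem \ref{jiang}, for every $y$ the class $v$ is annihilated by
\[
T_y:=e^{L_x}(F_y-r_XL_y)e^{-L_x}.
\]
We compute this operator in two cases, using $[h,L_y]=2L_y$ and $[L_x,L_y]=0$.

First take $y=x$. Then $[L_x,F_x]=\frac12q(x)h$ and $[L_x,[L_x,F_x]]=-q(x)L_x$, and the higher commutators vanish. Therefore
\[
T_x=F_x+\tfrac12q(x)h-\bigl(\tfrac12q(x)+r_X\bigr)L_x=F_x-r_Xh.
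\]
Let $v_d$ be the non-zero component of $v$ of highest degree. The component of degree $d$ of the equation $T_xv=0$ is $r_X(d-2n)v_d=0$. Hence $d=2n$.

Now take $y$ orthogonal to $x$. Polarizing the identity of Theorem \ref{llv} gives $[L_x,F_y]=-[L_y,F_x]$. It follows that
\[
[L_x,[L_x,F_y]]=-[L_y,[L_x,F_x]]=q(x)L_y,
\]
and so
\[
T_y=F_y+[L_x,F_y]-2r_XL_y.
\]
The three terms have degrees $-2$, $0$ and $2$. Since $v$ vanishes above degree $2n$, the component of degree $2n+2$ of $T_yv=0$ is $2r_X\,y\,z(x)=0$.
\eprf

The intersection numbers of virtual planes recover the Riemann--Roch polynomial.

\begin{cor}\label{pairing}
For $x,x'\in\mathcal{Q}$ we have $\langle z(x),z(x')\rangle=\RR_X(q(x'-x))$. In particular $\langle z(x),z(x)\rangle=n+1$.
\end{cor}
\prf
By (\ref{rr}) and Proposition \ref{vanishing},
\[
\RR_X(q(x'-x))=\int_X\bigl(e^{-x}\sq\bigr)\bigl(e^{x'}\sq\bigr)=\int_Xz(-x)\,z(x').
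\]
Moreover $z(-x)=(-1)^nz(x)$, because $\sq$ lives in degrees divisible by four.
\eprf

When $x$ defines a wall, no K\"ahler class is orthogonal to it. The Hodge--Riemann relations can still be applied to $W_x$, once $x$ has been moved by an automorphism of the cohomology ring.

\begin{lem}\label{definite}
For every $x\in\mathcal{Q}$, the form $\langle\ ,\ \rangle$ is positive definite on $W_x$.
\end{lem}
\prf
Let $\omega$ be a K\"ahler class, and let $\Pi\subset H^2(X,\IR)$ be the positive three-space spanned by $\omega$, $\mathrm{Re}\,\sigma$ and $\mathrm{Im}\,\sigma$. Since $q(x)<0$, the hyperplane $x^\perp$ also contains a positive three-space. The group of Theorem \ref{llv} acts transitively on positive three-spaces, and an element $\gamma$ of it maps $W_x$ isometrically onto $W_{\gamma x}$. We may thus assume that $\Pi\subset x^\perp$.

A class $a\in W_x$ is then annihilated by $\sigma$, $\overline\sigma$ and $\omega$. Multiplication by $\sigma$ is injective on $H^{i,j}(X)$ for $i<n$, and multiplication by $\overline\sigma$ is injective for $j<n$ (see \cite{Fujiki}). Hence $a$ has type $(n,n)$. It is real and $\omega$-primitive, so the Hodge--Riemann relations give $(-1)^n\int_Xa^2>0$ unless $a=0$.
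\eprf

\section{Walls defined by Lagrangian planes}\label{walls}

Let $P\subset X$ be a Lagrangian plane and let $\ell$ be the class of a line in it. The restriction of $y\in H^2(X,\IR)$ to $P$ is $q(y,\ell)$ times the hyperplane class. By (\ref{lagr}) we obtain, for every $x'\in\mathcal{Q}$,
\begin{equation}\label{zP}
\langle z(x'),[P]\rangle=(-1)^n\int_Pe^{x'}\td_P\,e^{-c_1(P)/2}=B(-q(x',\ell)).
\end{equation}
If $q(\ell)<0$, we put
\[
t(P):=\sqrt{-2r_X\,q(\ell)},\qquad x_P:=\frac{2r_X}{t(P)}\,\ell\in\mathcal{Q},
\]
so that $-q(x_P,\ell)=t(P)$. We first consider several planes which define the same wall.

\begin{teo}\label{bessel}
Let $P_1,\dots,P_k\subset X$ be pairwise disjoint Lagrangian planes. Suppose that their line classes lie on one ray of negative square, and let $x$ be the point of $\mathcal{Q}$ on this ray. Put $t_i=t(P_i)$. Then
\begin{equation}\label{ineq}
\sum_{i=1}^kB(t_i)^2\leq(n+1)^2.
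\end{equation}
Equality holds if and only if $(n+1)\,z(x)=\sum_iB(t_i)[P_i]$, and in that case
\begin{equation}\label{rrformula}
\RR_X(u)=\frac{1}{n+1}\sum_{i=1}^kB(t_i)\,B\Bigl(t_i\bigl(1+\frac{u}{4r_X}\bigr)\Bigr).
\end{equation}
\end{teo}
\prf
A class orthogonal to $x$ restricts to zero on each $P_i$, so $[P_i]\in W_x$. By Proposition \ref{vanishing} and Lemma \ref{definite}, the $[P_i]$ and $z(x)$ thus belong to one Euclidean space. The planes are disjoint, so (\ref{lagr}), (\ref{zP}) and Corollary \ref{pairing} give
\[
\langle[P_i],[P_j]\rangle=(n+1)\delta_{ij},\qquad
\langle z(x),[P_i]\rangle=B(t_i),\qquad
\langle z(x),z(x)\rangle=n+1.
\]
The square of the norm of $z(x)-\frac{1}{n+1}\sum_iB(t_i)[P_i]$ is therefore
\[
n+1-\frac{1}{n+1}\sum_iB(t_i)^2.
\]
This proves (\ref{ineq}) and the description of equality.

Suppose that equality holds. Take $x'\in\mathcal{Q}$ and put $u:=q(x'-x)=-4r_X-2q(x,x')$. The line class of $P_i$ is $\ell_i=\frac{t_i}{2r_X}x$, so that
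\[
-q(x',\ell_i)=t_i\Bigl(1+\frac{u}{4r_X}\Bigr).
\]
We pair the expression for $z(x)$ with $z(x')$. By Corollary \ref{pairing} and (\ref{zP}), this gives (\ref{rrformula}) for this value of $u$. Since $x^\perp$ contains positive vectors, $u$ takes infinitely many values as $x'$ varies in $\mathcal{Q}$. Hence the two polynomials agree.
\eprf

\begin{teo}\label{main}
Let $X$ be an IHS manifold of dimension $2n$, let $P\subset X$ be a Lagrangian plane, and let $\ell$ be the class of a line in $P$. Then
\[
q(\ell)\geq-\frac{(n+3)^2}{8r_X}.
\]
If $q(\ell)<0$, equality holds if and only if $[P]=z(x_P)$. In the case of equality,
\[
[P]=\Bigl[\exp\Bigl(\frac{4r_X}{n+3}\,\ell\Bigr)\sq\Bigr]_{2n}
\qquad\text{and}\qquad
\RR_X(u)=\binom{\frac{n+3}{8r_X}\,u+n+1}{n},
\]
where the subscript denotes the component in $H^{2n}(X,\IQ)$.
\end{teo}
\prf
We may assume that $q(\ell)<0$. Theorem \ref{bessel} with $k=1$ gives $|B(t(P))|\leq n+1$. By (\ref{values}) and the properties of $B$ recalled there, this means that $t(P)\leq\frac{n+3}{2}$, which is the stated inequality. Furthermore, $|B(t(P))|=n+1$ holds only for $t(P)=\frac{n+3}{2}$, and then $B(t(P))=n+1$. The remaining assertions are the equality case of Theorem \ref{bessel}.
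\eprf

We call $P$ {\it critical} if it attains the bound. The polynomial above is the Riemann--Roch polynomial $\binom{u/2+n+1}{n}$ of $\hskn$-type, once $q$ is rescaled so that $r_X=\frac{n+3}{4}$. The generalized Kummer polynomial is obtained in the same way.

\begin{cor}\label{kummer}
Let $\ell$ be a curve class with $q(\ell)\leq-\frac{(n+1)^2}{8r_X}$. Then $X$ contains at most $(n+1)^2$ pairwise disjoint Lagrangian planes with line class $\ell$. If it contains $(n+1)^2$ of them, then $q(\ell)=-\frac{(n+1)^2}{8r_X}$ and
\[
\RR_X(u)=(n+1)\binom{\frac{n+1}{8r_X}\,u+n}{n}.
\]
\end{cor}
\prf
Each of the planes has $t_i\geq\frac{n+1}{2}$. Hence $B(t_i)\geq1$, with equality only if $t_i=\frac{n+1}{2}$. We conclude by Theorem \ref{bessel}.
\eprf

\begin{rem}
In the notation of \cite[\S3]{Camere}, let $\delta\in\Delta(L)$ be a primitive class proportional to the line class of a Lagrangian plane. That line class is a non-zero integral multiple of $\delta/\divi\delta$. Theorem \ref{main} therefore gives
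\[
q(\delta)\geq-\frac{(n+3)^2}{8r_X}(\divi\delta)^2
\]
for all the walls of this kind in the period domain.
\end{rem}

\section{Singular fibres of Lagrangian fibrations}\label{fibres}

Let $f:X\rightarrow\IP^n$ be a Lagrangian fibration with a holomorphic section $s$, and let $\Delta\subset\IP^n$ be its discriminant. The image of $s$ is a Lagrangian plane $P$; let $\ell$ be its line class. We are going to express both $r_X$ and $q(\ell)$ as sums over the singular fibres.

\subsection{Semistable fibres}

Let $\Lambda\subset\IP^n$ be a general line and put $Y:=f^{-1}(\Lambda)$, a smooth variety of dimension $n+1$.

We recall Mumford's degenerations of rank one \cite{Mumford}. Let $\Psi$ be the smooth toric surface whose cones are spanned by $(j,1)$ and $(j+1,1)$, for $j\in\IZ$. Let $(w_1,\tau)$ be the coordinates on its torus. The fibre of $\tau:\Psi\rightarrow\IC$ over $0$ is an infinite chain of rational curves. Restrict $\Psi\times(\IC^*)^{n-1}$, with fibre coordinates $w_1,\dots,w_n$, to a small disc around $\tau=0$. Let $\IZ^n$ act by multiplying $(w_1,\dots,w_n)$ with periods $\lambda_1(\tau),\dots,\lambda_n(\tau)$. The first entry of $\lambda_1$ is $\tau^k$ times a unit, for some $k\geq1$, and all the other entries of the periods are units. The action is required to be free and proper, with quotient proper over the disc.

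The central fibre of the quotient is a cycle of $k$ components, indexed by $\IZ/k\IZ$. Their normalizations are $\IP^1$-bundles which compactify a flat $\IC^*$-bundle over a torus $A$ of dimension $n-1$. The two boundary sections of such a bundle are disjoint and homologous. The singular locus of the fibre consists of $k$ copies of $A$, all homologous to each other. We say that this fibre has {\it type $I_k$}.

\begin{defi}
The fibration $f$ is {\it semistable in codimension one} if $Y\rightarrow\Lambda$ is of this form near each singular fibre.
\end{defi}

For the other possible fibres see \cite{HO}. It is a conjecture of Sawon that a general Lagrangian fibration has semistable general singular fibres; see \cite{KOS} for recent progress. We assume from now on that $f$ is semistable in codimension one. After a translation, $s$ is given in each local model by $w_1=\dots=w_n=1$, so that it meets the component of index $0$.

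Let $g:=f^*c_1(\mathcal{O}(1))$. Then $q(g)=0$ and $q(g,\ell)=1$. Thus $\Pic(X)$ contains a class of positive square, and $X$ is projective \cite{Huybrechts}. We put
\[
\theta:=\ell-q(\ell)\,g\in\Pic(X)_{\IQ}.
\]
This class satisfies
\[
q(\theta,g)=1,\qquad q(\theta,\ell)=0,\qquad q(\theta)=-q(\ell).
\]
Expanding (\ref{fujiki}) for $y=\theta+cg$ in powers of $c$, we find that $V:=\int_X\theta^ng^n$ is positive and that
\begin{equation}\label{expand}
\int_Y\theta^{n+1}=\frac{n+1}{2}\,q(\theta)\,V,\qquad
\int_Yc_2(X)\,\theta^{n-1}=\frac{24\,r_X}{n}\,V.
\end{equation}
For a singular fibre of $Y$, let $e$ be the degree of $\theta$ on a ruling of the component of index $0$, and let $a:=\int_A\theta^{n-1}$.

\begin{lem}\label{degrees}
The class $\theta$ has degree zero on the rulings of the components of non-zero index. Moreover $a>0$, $e>0$ and $V=nea$.
\end{lem}
\prf
Let $\gamma$ be a ruling of a component of non-zero index, and let $E$ be the prime divisor of $f^{-1}(\Delta)$ containing this component. Monodromy along $f(E)$ permutes transitively the components of a general fibre of $E\rightarrow f(E)$, and it fixes the component met by the section. Hence $E$ contains no component of index $0$, and is disjoint from $s(\Lambda)$. This shows that $q(E,\ell)=0$.

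Choose a resolution $\tilde E$ of $E$ on which the ruling defines a morphism to a smooth projective variety $S$ of dimension $2n-2$. The pullback of $\sigma$ to $\tilde E$ comes from a form $\sigma_S$ on $S$. This form is generically non-degenerate, because $\sigma$ has rank $2n-2$ on a hypersurface. For a class $y$ of type $(1,1)$ we have
\[
\int_Xy\,[E]\,(\sigma\overline\sigma)^{n-1}=(y\cdot\gamma)\int_S(\sigma_S\overline\sigma_S)^{n-1}.
\]
The left hand side is a fixed non-zero multiple of $q(y,E)$. Hence $y\cdot\gamma=0$ if and only if $q(y,E)=0$. For $y=g$ this gives $q(g,E)=0$. Therefore $q(\theta,E)=0$, and so $\theta\cdot\gamma=0$.

It follows that only the component of index $0$ contributes to the degree $V$ of the fibre, and that $V=nea$.

It remains to show that $a>0$. Near $A$ the map to the disc is $\tau=uv$, where $u$ and $v$ are coordinates on two dual flat line bundles over $A$. These bundles are topologically trivial. Using a nowhere vanishing smooth section, we can thus push $A$ into a nearby smooth fibre. Classes orthogonal to $g$ restrict to zero on the smooth fibres \cite{Matsushita}. So, if $\omega$ is a K\"ahler class with $q(\omega,g)=1$, we obtain $a=\int_A\omega^{n-1}>0$.
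\eprf

We number the singular fibres of $Y$ by an index $j$, and write $k_j$, $e_j$ and $a_j$ for their invariants.

\subsection{The second Chern class}

The following is a version of Sawon's computation in \cite{Sawon}.

\begin{pro}\label{c2}
We have $r_X=\frac{1}{24}\sum_jk_j/e_j$.
\end{pro}
\prf
Let $\Sigma\subset Y$ be the union of the singular loci of the fibres. The local equation $\tau=uv$ gives an exact sequence
\[
0\longrightarrow f^*\Omega_\Lambda\longrightarrow\Omega_Y\longrightarrow\Omega_{Y/\Lambda}(\log)\longrightarrow\mathcal{O}_\Sigma\longrightarrow0.
\]
Locally over $\Lambda$, the bundle $\Omega_{Y/\Lambda}(\log)$ is trivialized by the invariant forms, which are the $dw_i/w_i$ near a singular fibre. It is therefore pulled back from $\Lambda$, and so is the normal bundle of $Y$ in $X$. Products of two classes of positive degree pulled back from a curve vanish, so $c_2(X)|_Y=[\Sigma]$. By Lemma \ref{degrees},
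\[
\int_Yc_2(X)\,\theta^{n-1}=\sum_jk_ja_j=\frac{V}{n}\sum_j\frac{k_j}{e_j}.
\]
We conclude by comparing with (\ref{expand}).
\eprf

\subsection{The square of the line}

We now compute $\int_Y\theta^{n+1}$. As in Tate's construction of canonical heights, we compare $\theta$ with its pullback under multiplication by two on the fibres, taking $s$ as the origin.

\begin{lem}\label{symmetric}
The inversion of the smooth fibres extends to an involution $\iota$ of $Y$, and $\iota^*\theta=\theta$ in $\Pic(Y)_{\IQ}$.
\end{lem}
\prf
In the local model the extension is induced by $(j,1)\mapsto(-j,1)$. Inversion also defines a birational involution $\iota_X$ of $X$. It is an isomorphism in codimension one and acts on $\Pic(X)$ as an isometry \cite{Huybrechts}. Since $\Lambda$ is general, $Y$ meets the indeterminacy locus in codimension at least two. Hence $(\iota_X^*D)|_Y=\iota^*(D|_Y)$ for every $D\in\Pic(X)$.

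The curve $s(\Lambda)$ is fixed by $\iota$, so $q(\iota_X^*D,\ell)=q(D,\ell)$ for all $D$. It follows that $\iota_X^*\ell=\ell$. Since also $\iota_X^*g=g$, the class $\theta$ is invariant.
\eprf

\begin{pro}\label{height}
We have $q(\ell)=-\frac{1}{12}\sum_jk_je_j$.
\end{pro}
\prf
Let $\tilde Y\rightarrow Y$ be the blow-up of $\Sigma$; we still write $\theta$ for the pullback of $\theta$. In the local model, the blow-up adds the rays $(2j+1,2)$ to the fan. The linear map $(i,i')\mapsto(2i,i')$ sends the cones of the new fan onto those of the old one. Therefore multiplication by two extends to a morphism $m:\tilde Y\rightarrow Y$, of degree $4^n$.

By Lemma \ref{symmetric} and the theorem of the cube, the class
\[
D:=4\theta-m^*\theta
\]
is trivial on the generic fibre. It has degree zero on the section, because $q(\theta,\ell)=0$. We can thus represent it by a $\IQ$-divisor supported on those components of the singular fibres which do not meet the section.

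We determine this divisor along a fibre of type $I_k$. The components $E_\xi$ of the corresponding fibre of $\tilde Y$ are indexed by $\xi\in\frac12\IZ/k\IZ$. Their multiplicity $\mu_\xi$ is $1$ if $\xi$ is an integer, and $2$ otherwise. Let $\gamma_\xi$ be a ruling of $E_\xi$, and write the part of $D$ in this fibre as
\[
D'=\sum_\xi\mu_\xi\,\varphi(\xi)\,E_\xi,\qquad\varphi(0)=0.
\]
The curve $\gamma_\xi$ meets the adjacent component once at each of its two ends, and the whole fibre has degree zero on it. Hence
\begin{equation}\label{laplace}
D\cdot\gamma_\xi=\frac{2}{\mu_\xi}\,\varphi''(\xi),\qquad\text{where }
\varphi''(\xi):=\varphi(\xi+\tfrac12)+\varphi(\xi-\tfrac12)-2\varphi(\xi).
\end{equation}
On the other hand, $m$ maps $\gamma_\xi$ with degree $2/\mu_\xi$ onto a ruling of the component of index $2\xi$. By Lemma \ref{degrees}, $m^*\theta\cdot\gamma_\xi$ equals $2e/\mu_\xi$ for $\xi\in\lbrace0,k/2\rbrace$ and vanishes otherwise. Likewise $\theta\cdot\gamma_\xi$ equals $e$ for $\xi=0$ and vanishes otherwise. So $\varphi''(0)=e$, $\varphi''(k/2)=-e$, and $\varphi''$ is zero elsewhere. The unique solution with $\varphi(0)=0$ is
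\[
\varphi(\xi)=e\dist(\xi,k\IZ).
\]

Next we compute the intersection numbers of $D'$. For $\xi\neq0$, the restriction of $\theta$ to $E_\xi$ is numerically a pullback from $A$. Thus $\theta^n\cdot E_\xi=0$, and $\theta^{n-1}\cdot E_\xi$ is numerically equivalent to $a\gamma_\xi$. Using (\ref{laplace}) we find
\[
\theta^n\cdot D'=0,\qquad
\theta^{n-1}\cdot D'^2=2a\sum_\xi\varphi(\xi)\varphi''(\xi)=-ke^2a.
\]
The restriction of $D'$ to $E_\xi$ is numerically a combination of the two boundary sections, as one sees by subtracting $\varphi(\xi)$ times the fibre. These sections are disjoint and homologous, so the restriction has square zero. Hence $D'^3$ is numerically trivial.

We can now expand $(m^*\theta)^{n+1}=(4\theta-D)^{n+1}$, and we get
\[
4^n\int_Y\theta^{n+1}=4^{n+1}\int_Y\theta^{n+1}-4^{n-1}\binom{n+1}{2}\sum_jk_je_j^2a_j.
\]
Since $ne_ja_j=V$, this gives
\[
\int_Y\theta^{n+1}=\frac{(n+1)V}{24}\sum_jk_je_j.
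\]
By (\ref{expand}), $-q(\ell)=q(\theta)=\frac{1}{12}\sum_jk_je_j$.
\eprf

\subsection{The degree of the discriminant}

The polarization enters Propositions \ref{c2} and \ref{height} through the weights $1/e_j$ and $e_j$, so it can be eliminated by multiplying the two formulas.

\begin{teo}\label{discr}
Let $X$ be an IHS manifold, and let $f:X\rightarrow\IP^n$ be a Lagrangian fibration which has a section and is semistable in codimension one. Let $I_{k_1},I_{k_2},\dots$ be the types of the singular fibres over a general line. Then
\[
\deg\Delta\ \leq\ \sum_jk_j\ \leq\ 6(n+3).
\]
If $\sum_jk_j=6(n+3)$, then all the $e_j$ are equal and the section is a critical plane. In particular,
\[
\RR_X(u)=\binom{\frac{n+3}{8r_X}\,u+n+1}{n}.
\]
\end{teo}
\prf
The degree of the reduced hypersurface $\Delta$ is the number of indices $j$, which gives the first inequality. This number is positive by Proposition \ref{c2}, so $q(\ell)<0$. Propositions \ref{c2} and \ref{height} and the Cauchy--Schwarz inequality give
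\[
t(P)^2=-2r_X\,q(\ell)=\frac{1}{144}\Bigl(\sum_j\frac{k_j}{e_j}\Bigr)\Bigl(\sum_jk_je_j\Bigr)\geq\frac{1}{144}\Bigl(\sum_jk_j\Bigr)^2,
\]
with equality if and only if all the $e_j$ are equal. By Theorem \ref{main}, $t(P)\leq\frac{n+3}{2}$. This proves the second inequality, and the statement about equality follows from the same theorem.
\eprf

\begin{rem}
The bound also holds for every fibration which is isomorphic to such an $f$ locally over $\IP^n$, since the singular fibres are then the same. It thus applies to all Tate--Shafarevich twists of $f$, which in general have no section.
\end{rem}

\section{The cases of equality}\label{examples}

We finish by checking that the bounds are sharp. For $n=1$, Theorems \ref{main} and \ref{discr} give the numbers $-2$ and $24$.

\smallskip
{\bf Hilbert schemes.} Let $S$ be a general $K3$ surface of genus $n\geq2$, with polarization $H$. The compactified Jacobian of degree zero of $|H|\cong\IP^n$ is of $\hskn$-type. It has a section and is semistable in codimension one. A general pencil in $|H|$ contains $24+3H^2=6(n+3)$ nodal curves. Hence Theorems \ref{main} and \ref{discr} are sharp in every dimension.

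For $\hskn$-type, a plane is critical exactly when $q(\ell)=-\frac{n+3}{2}$. Bakker \cite{Bakker} proved this equality whenever $\ell$ spans an extremal ray of the Mori cone. Theorem \ref{main} then gives Song's formula
\[
[P]=\bigl[e^{\ell}\sq\bigr]_{2n}
\]
for all such planes, whether or not $\ell$ is primitive.

\smallskip
{\bf O'Grady's tenfolds.} The intermediate Jacobian fibration of a general cubic fourfold \cite{LSV} has a zero section and is semistable in codimension one. Its discriminant is the dual of the cubic, of degree $48=6(5+3)$. So the zero section is critical, and its class is given by Theorem \ref{main}. We recover the result of R\'ios Ortiz \cite{RiosOrtiz} that these tenfolds have the Riemann--Roch polynomial of $K3^{[5]}$-type, up to the scale of $q$. This example also shows that a critical plane does not determine the deformation type.

\smallskip
{\bf Generalized Kummer varieties.} Let $(T,H)$ be a general abelian surface with a polarization of type $(1,n+1)$, where $n\geq2$. The kernels of the maps $J(C)\rightarrow T$, for $C\in|H|$, compactify to a Lagrangian fibration on a manifold of generalized Kummer type. The composition $\Pic^0(T)\rightarrow J(C)\rightarrow T$ has a kernel of order $(n+1)^2$, independent of $C$. Restricting these line bundles to the curves $C$ gives $(n+1)^2$ disjoint sections. They differ by tensor products with elements of $\Pic^0(T)$, which act trivially on $H^2$, so they have the same line class. By \cite{Nanni} its square is $-\frac{n+1}{2}=-\frac{(n+1)^2}{8r_X}$. Hence Corollary \ref{kummer} is sharp as well.

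\end{document}
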